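\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\e{\epsilon}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\B{\mathcal{B}}
\def\U{\mathcal{U}}
\def\V{\mathcal{V}}
\def\HH{\mathcal{H}}
\def\K{\mathcal{K}}
\def\N{\mathcal{N}}
\def\sF{\mathsf{F}}
\def\sG{\mathsf{G}}
\def\lv{\langle v\rangle}
\def\one{\mathbf{1}}

\begin{document}

\title[Blow-up of Boltzmann Equation]{Finite Time Blow-up of Boltzmann Equation with a Smooth External Potential in a Smooth Bounded Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the three-dimensional cutoff Boltzmann equation can become singular in finite time for Maxwell molecules and for hard potentials with $\gamma\le\frac12$. For each such kernel we construct a bounded $C^\infty$ domain with specular reflection, a time-independent potential which is arbitrarily small in $C^\infty$, and a smooth compactly supported initial datum, for which the $L^\infty$ norm of the solution blows up. The datum may also be a smooth perturbation of the equilibrium with arbitrarily small relative entropy. The known singular solutions come from Euler implosions and require $\gamma>\sqrt3$. Our mechanism is evaporative cooling of a thin layer of gas gliding along the wall.
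\end{abstract}

\maketitle

\section{Introduction}

We study the Boltzmann equation with a time-independent external potential
\begin{equation}\label{BE}
F_t+v\cdot\nabla_xF-\nabla\Phi(x)\cdot\nabla_vF=Q(F,F),\qquad F(0,x,v)=F_0(x,v),
\end{equation}
for $v\in\R^3$ and $x$ in a bounded domain $\Omega\subset\R^3$, with specular reflection
\begin{equation}\label{BC}
F(t,x,v)=F\big(t,x,v-2(v\cdot n(x))n(x)\big),\qquad x\in\partial\Omega .
\end{equation}
The collision operator is
\[
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}B(v-u,\omega)\,[F(u')F(v')-F(u)F(v)]\,d\omega\,du=Q_+(F,F)-\nu(F)F,
\]
where $v'=v-[(v-u)\cdot\omega]\omega$ and $u'=u+v-v'$. We regard $Q_+$ as a symmetric bilinear form. The kernel is the usual one with Grad's cutoff,
\begin{equation}\label{kernel}
B=|v-u|^\gamma b(\theta),\qquad 0<b(\theta)\le C|\cos\theta|\ \text{ a.e.},\qquad\cos\theta=\frac{(v-u)\cdot\omega}{|v-u|}.
\end{equation}
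With $\E=\frac12|v|^2+\Phi(x)$, the local Maxwellian $\mu_E=e^{-\E}$ is a steady state. By a solution we mean a nonnegative mild solution which is bounded by a Gaussian in $v$ on each compact time interval. Data with a Gaussian bound have a unique solution on a maximal interval $[0,T_*)$, see the appendix. The basic question of the large data theory is whether $T_*=\infty$.

The answer is known to be positive in many situations close to equilibrium, beginning with Ukai \cite{Uk}. Guo \cite{Guo} treated bounded domains, and Kim \cite{Kim} treated large potentials on the torus. Duan, Huang, Wang and Yang \cite{DHWY} and Duan and Wang \cite{DW} showed that the amplitude of the data can be arbitrary if an integral norm is small. G. Wang and Y. Wang \cite{WW} proved such a theorem in the presence of a large potential, and their paper is our starting point. See \cite{DKL} for specular reflection and \cite{KL} for a potential together with a wall. All these results need a smallness condition which depends on the amplitude. Without smallness one has the renormalized solutions of DiPerna and Lions \cite{DL}, and conditional results such as \cite{DV,HJKLP}, which assume uniform bounds on the solution.

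The first singular solutions were found recently. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} lifted a self-similar Euler implosion to the Landau equation. Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} did so for the cutoff Boltzmann equation, and \cite{NC} treats the non-cutoff case. These works require $\sqrt3<\gamma\le2$, whereas inverse power laws and hard spheres have $\gamma\le1$. Golding, Henderson and Silvestre \cite{GHS} showed that the known implosions cannot be lifted in this way when $\gamma<\sqrt3$. We use a different mechanism, which reaches physical kernels.

\begin{theorem}\label{main}
Let $0\le\gamma\le\frac12$ and assume \eqref{kernel}. There exist a bounded $C^\infty$ domain $\Omega$, a potential $\Phi\in C^\infty(\overline\Omega)$ and a function $0\le f_0\in C_c^\infty(\Omega\times\R^3)$ such that the solution of \eqref{BE}, \eqref{BC} with $F_0=f_0$ satisfies
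\[
T_*<\infty,\qquad\lim_{t\uparrow T_*}\|F(t)\|_{L^\infty}=\infty .
\]
The velocity decay is not lost: $F\le Ce^{-|v|^2/4}$ for $|v|\ge3$ and $t<T_*$. The same holds with $F_0=\mu_E+f_0$, for a suitable $f_0$. Moreover, $\Omega$ can be taken arbitrarily close in $C^\infty$ to a convex body, $\Phi$ arbitrarily small in $C^\infty$, and $\iint f_0(1+|\ln f_0|)\,dx\,dv$ arbitrarily small.
\end{theorem}

\begin{remark}
The theorem covers cutoff Maxwell molecules and the exponents of the inverse power forces of orders $5$ to $9$. The kernel is prescribed, and the problem is autonomous and conserves mass and energy. In this setting, therefore, small relative entropy cannot give global bounded solutions with a threshold that is uniform in the amplitude and under small changes of $\Omega$ and $\Phi$. We do not settle the cases of hard spheres, of $\Phi=0$, or of convex or periodic domains, which are the domains in Villani's regularity conjecture (see \cite{JSWZZ}). The essential use of $\gamma\le\frac12$ is in \eqref{exponents}.
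\end{remark}

Let us describe the construction. A cold bunch of gas glides along the wall with speed of order one, and the curvature presses it against the wall like a gravity. By varying this gravity along the path, we lift the most energetic particles far above the others. The rest relaxes to a colder Maxwellian with a higher peak. This is the evaporative cooling of atomic physics \cite{LRW}, in the form proposed for guided beams in \cite{Man,LG}. In the $n$-th cycle the thermal speed is $\lambda^n$, with $\lambda<1$, and the deformation of the wall is exponentially small in $n$. The lengths of the cycles are summable but decay more slowly than any exponential. So infinitely many cycles fit on a $C^\infty$ wall.

There are two main difficulties. First, the bunch has edges, where the gas is far from equilibrium. We remove them with velocity filters, which is the reason for the potential, and we prove a rigidity theorem which shows that the remaining gas is locally homogeneous. Second, the evaporated gas of all earlier cycles stays near the wall, and we cannot follow it. We estimate it using only Liouville's theorem and a count of crossings of trajectories.

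Section \ref{S2} contains the preliminaries. Section \ref{S3} studies the limiting model of a cooling cycle, and Section \ref{S4} constructs $\Omega$ and $\Phi$. Theorem \ref{main} is proved in Section \ref{S5}. Local existence and stability are in the appendix.

\smallskip
\noindent{\bf Notations:} $C$ is a large constant and $\sigma>0$ a small exponent, and both may change from line to line. We write $a\sim b$ for comparable quantities. Sums over scales are dyadic, and statements about trajectories hold almost everywhere. We fix
\[
\e=\tfrac9{20},\qquad r=\tfrac{61}{20},\qquad r'=\tfrac r{r-1},\qquad\kappa=3+\gamma-\tfrac{4+\e}r,\qquad\kappa_1=1-\gamma+\e<\tfrac32 .
\]

\section{Preliminaries}\label{S2}

\subsection{Characteristics near the wall}
Let $\varrho$ be the distance to the $x_3$-axis. Take a smooth convex body of revolution in $\{x_3>0\}$ which contains $\{\varrho<3,\ 0<x_3<3\}$. We obtain $\Omega$ by bending its flat face near $\varrho=1$. There the meridian of $\partial\Omega$ is the curve
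\[
(\varrho,x_3)'(s)=\bar v_1(\cos\psi,\sin\psi),\qquad\varrho(0)=1,\qquad\bar v_1=(2-\varrho^{-2})^{1/2},\qquad\bar v_2=\varrho^{-1},
\]
where $\psi(s)$ is small and supported near $0$. Its curvature is $\varkappa=\psi'/\bar v_1$. Farther out it is joined smoothly to the flat face. Let $z$ be the distance to the wall, and let $(v_1,v_2,q)$ be the meridional, azimuthal and normal components of $v$. We take $\Phi=\phi(s)z$ for $z\le1$, cut off for larger $z$. All solutions will be axisymmetric.

The \emph{label} $w=(\E-1,\ \varrho v_2-1)$ is conserved, $q$ changes sign at $z=0$, and
\[
\dot s=\frac{v_1}{\bar v_1(1-\varkappa z)},\qquad\dot z=q,\qquad-\dot q=\mathcal G:=\phi+\frac{\varkappa v_1^2}{1-\varkappa z}+\frac{v_2^2\sin\psi}\varrho .
\]
Thus $s$ is the travel time of the reference particle $w=0$, $z=q=0$. We shall prescribe $\psi$ and a function $g(s)$, the \emph{gravity}, and define $\phi$ by requiring $\mathcal G=g$ for this particle. Let $\iota=|g|+|g'|+|\psi|+|\psi'|+|\psi''|$, and let $\delta_i(s,w)=O(|w|)$ be the value of $v_i^2-\bar v_i^2$ at $z=q=0$. For small $w,z,q$ we use $s$ as the evolution variable and put $p=\bar v_1q/v_1$. Since $v_1^2=2\E-q^2-v_2^2-2\phi z$,
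\begin{equation}\label{flow}
\begin{split}
\mathcal G&=g+\varkappa\delta_1+\varrho^{-1}\delta_2\sin\psi+O(\iota q^2+\iota^2z),\qquad\frac{dz}{ds}=(1-\varkappa z)p,\\
\frac{dp}{ds}&=-\mathcal G\,\big(1+O(|w|+q^2+\iota z)\big)+O\big(|q|(|w|+q^2+\iota|q|+\iota z)\big).
\end{split}
\end{equation}
The flow preserves $dt\,dw\,dz\,dq$ and commutes with translations in $t$. A \emph{trajectory} is an orbit with $t$ forgotten. Functions of the trajectory are called \emph{free}, and $\|\cdot\|_1$, $\|\cdot\|_r$ are their norms for $dw\,dz\,dq$.

Given a trajectory $Z$ and a velocity $v$ at one of its points, set $P=|p-p_Z|$. Then $|v-v_Z|\sim|w-w_Z|+P$. In the next lemma all integrands are evaluated at the position of $Z$.

\begin{lemma}\label{cross}
Let $f\ge0$ be free. Suppose that on an interval $I$ the total variation of $p$, reflections excluded, is at most $\Gamma$, both for $Z$ and on the support of $f$. Then for every $w$ and $R>0$,
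\begin{equation}\label{LS}
\int_I\int_{P\le R}P^2f\,dq\,ds\le C(\Gamma+R)\int f\,dz\,dq .
\end{equation}
If these trajectories have at most $j$ reflections, and the variation of $p-p_Z$ between reflections is at most $\Gamma'$, then $\Gamma+R$ can be replaced by $\Gamma'+(j+1)R$. If $f$ is supported in $|w|\le a$, then
\begin{equation}\label{LSr}
\int_I\int_{P\le R}\Big(1+\frac a{|w-w_Z|}\Big)f\,dv\,ds\le C|I|^{1/r'}a^{2/r'}R^{1-3/r}(\Gamma+R)^{1/r}\|f\|_r ,
\end{equation}
and likewise with any exponent larger than $3$ in place of $r$.
\end{lemma}

\begin{proof}
The flux of trajectories across $Z$ is comparable to $P\,dq\,ds$. So for \eqref{LS} it suffices to bound $\sum P\one_{P\le R}$ over the crossings of one trajectory with $Z$. The sign of $p-p_Z$ alternates at successive crossings. Hence on any interval the sum is at most $R$ plus the variation of $p-p_Z$. This proves the second statement.

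If both trajectories have $|p|\le10\Gamma$, the full variations are $O(\Gamma)$, because reflections only increase $p$. Otherwise one of them has $|p|\ge9\Gamma$ throughout, and so reflects at most once. The other either has $|p|\le3\Gamma$ throughout, and then there are at most two crossings, or it also reflects at most once. This proves \eqref{LS}. For \eqref{LSr}, apply \eqref{LS} to $f^r$ and use H\"older's inequality, noting that $\frac2{r-1}<1$ and $r'<2$.
\end{proof}

\subsection{Useful inequalities}
Let $E$ be the plane through $v$ normal to $v-u'$. By Carleman's representation \cite{Car} and \eqref{kernel}, for $f,h\ge0$,
\begin{equation}\label{Carl}
Q_+(f,h)(v)\le C\int\frac{f(u')}{|v-u'|}\int_Eh(v')|v'-u'|^{\gamma-1}\,dS(v')\,du'.
\end{equation}
We call $u',v'$ the \emph{parents} of $v$. The next lemma is in the spirit of \cite{Car,GMM}.

\begin{lemma}\label{steep}
Let $d(v)=(\zeta^2+|v-v_0|^2)^{1/2}$, $k\ge6$, $f\ge0$ and $0\le h\le d^{-k}$.

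(i) If $f$ is supported in $\{d\le d(v)/k\}$, then $Q_+(f,h)(v)\le\frac Ck\,\nu(f)(v)\,d(v)^{-k}$.

(ii) If $h$ is supported in $\{d\ge d(v)/k\}$, then $Q_+(f,h)(v)\le C_k\,d(v)^{1+\gamma-k}\int f(u')|v-u'|^{-1}du'$.
\end{lemma}

\begin{proof}
In (i), $|v-u'|\ge(1-\frac2k)d(v)$, and $d(v')\ge(1-\frac4k)|v'-u'|$ on $E$. So the inner integral in \eqref{Carl} is at most $\frac Ck|v-u'|^{1+\gamma}d(v)^{-k}$. In (ii) it is at most $C_kd(v)^{1+\gamma-k}$, because $h\le C_k(d(v)+|v'-v|)^{-k}$ and $|v'-u'|\ge|v'-v|$.
\end{proof}

By conservation of energy, one parent always has $d\ge d(v)/\sqrt2$. The next lemma is a form of the compactness of $Q_+$ discovered by Lions \cite{Lions}.

\begin{lemma}\label{weak}
For functions bounded by $1$ and supported in a fixed ball, $|Q_+(f,h)|\le C\|f\|_{L^1}^{2/3}$. If such functions converge weakly, then $Q_+$ and $\nu$ converge locally uniformly.
\end{lemma}

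\begin{proof}
The inequality follows from \eqref{Carl}. Write
\[
Q_+(f,h)(v)=\iint f(v+x)h(v+y)\,\mathsf b(|x|,|y|)\,\delta(x\cdot y)\,dx\,dy.
\]
Up to a uniformly small error, $\mathsf b$ is a finite sum of products supported away from $|x||y|=0$. Averaging over great circles is a compact operator on $L^2(\mathbb S^2)$, so each such form is compact on $L^2\times L^2$. The claim for $\nu$ is clear.
\end{proof}

We also use two standard facts.
\begin{itemize}
\item \emph{Averaging lemma} \cite{GLPS,DLM}. If $\partial_tf_j+v\,\partial_xf_j=S_j+\partial_vS_j'$ with $f_j,S_j,S_j'$ bounded in $L^2_{loc}$, then the averages of $f_j$ against test functions of $v$ are relatively compact in $L^2_{loc}(dt\,dx)$.
\item \emph{RAGE theorem} \cite{RS}. If a unitary group $U_t$ has no eigenvectors and $\mathcal C$ is compact, then $\frac1T\int_0^TU_{-t}\mathcal CU_t\,dt\to0$ in norm as $T\to\infty$.
\end{itemize}

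\section{The Averaged Equation}\label{S3}

All variables in this section are dimensionless. For constant $g>0$, the orbits of $\ddot z=-g$ with reflection at $z=0$ are labelled by the action $J=(q^2+2gz)^{3/2}/g$. Given $G(J,w)$ with $w\in\R^2$, apply $Q$ in the velocity $(w,q)$ at each height $z$, and take the time average over each orbit. We call the result $\bar Q_g(G,G)$, and omit the subscript when $g=1$.

The equation $\partial_yG=\bar Q(G,G)$ conserves mass, momentum and energy for the measure $dw\,dz\,dq$. Let $\pi(G)=(m,\vartheta,u)$ be the mass, temperature and mean velocity of the Maxwellian
\[
\M_{\pi}=Cm\vartheta^{-5/2}\exp\big(-(|w-u|^2+J^{2/3})/2\vartheta\big)
\]
with the same invariants as $G$. We write $\M_u$ when $m=\vartheta=1$, and $\M=\M_0$.

\subsection{Relaxation}
Let $\lv=(1+|w|^2+J^{2/3})^{1/2}$ and $\|G\|_k=\sup\lv^k|G|$. The norm $\|G\|_{k,u}$ is the same with $w-u$ in place of $w$. Write the linearization at $\M$ as $-\nu_0+\K$, where $\nu_0\sim\lv^\gamma(1+J)^{-2/3}$.

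At height $z$, the weight $\lv$ is the function $d$ of Lemma \ref{steep} with $\zeta^2=1+2z$. Fix a large $\beta\ge30$ and let $k\in\{\beta,\beta+1\}$. That lemma gives, for the gain and the loss terms,
\begin{equation}\label{bil}
|\bar Q_\pm(f,h)|\le C\nu_0\lv^{-k}\big(\|f\|_k\|h\|_\beta+\|f\|_\beta\|h\|_k\big).
\end{equation}
It also gives, for $\mathsf w=\lv^{-k}$ and some $R$,
\begin{equation}\label{tail}
|\K|\mathsf w\le\tfrac18\nu_0\mathsf w\qquad\text{for }\lv\ge R .
\end{equation}
Inequality \eqref{tail} holds for $\mathsf w=\M^{2/3}$ as well. Indeed, Grad's estimate (see \cite[\S2.2]{WW}) bounds the left side at height $z$, before averaging, by $Ce^{-z}(1+|w|+|q|)^{-1}\mathsf w$.

\begin{lemma}\label{relax}
There is $\eta_0>0$ with the following property. If $\|G_0-\M\|_\beta\le\eta_0$, then $\partial_yG=\bar Q(G,G)$ has a global solution. Let $h$ solve the linearization about $G$, with datum $h_0$.

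(a) $\|G(y)-\M\|_\beta\le C\|G_0-\M\|_\beta$ and $\|h(y)\|_\beta\le C\|h_0\|_\beta$.

(b) As $y\to\infty$, $G(y)$ tends to $\M_{\pi(G_0)}$, and $h(y)$ tends to the derivative of this Maxwellian in the direction $h_0$. The convergence is locally uniform in $(J,w)$, and uniform in $G_0$ and in $\|h_0\|_\beta\le1$.

(c) If $\|G_0-\M\|_{\beta+1}\le B_0$, then
\[
\lv^{\beta+1}|G(y)-\M|\le e^{-\nu_0y}\lv^{\beta+1}|G_0-\M|+\tfrac14(1-e^{-\nu_0y})B_0+C.
\]
The same holds for $h$, with $\|h_0\|_{\beta+1}$ in place of $B_0$ and $C_{B_0}\|h_0\|_\beta$ in place of $C$.
\end{lemma}

\begin{proof}
Let $f$ solve $\partial_yf+\nu_0f=\K f+S$ and have zero mass, momentum and energy. We claim that
\begin{equation}\label{maxreg}
\sup_y\|f\|_\beta\le C\|f(0)\|_\beta+C\sup_y\|S/\nu_0\|_\beta .
\end{equation}
For bounded solutions on $(-\infty,0]$ the first term is to be omitted.

If this fails, there are solutions with left side $1$ whose data and sources tend to $0$. By \eqref{tail} the supremum is nearly attained at a point with $\lv\le R$, and we shift time to that point. By Lemma \ref{weak} and Duhamel's formula, a weak limit $f$ is a nonzero bounded solution on $(-\infty,0]$ with $S=0$. The function $H=\sup_y|f|$ satisfies $\nu_0H\le|\K|H$. Iterating this on $\lv\ge R$, with both weights in \eqref{tail}, gives $H\le C\M^{2/3}$. This is the factorization idea of \cite{GMM}.

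Thus $\int f^2/\M$ is bounded and nonincreasing, and a limit of $f$ as $y\to-\infty$ has no dissipation. For that limit, $f/\M$ is a collision invariant at each height and a function of $(q^2+2z,w)$. It is therefore a combination of $1$, $w$ and $|w|^2+J^{2/3}$, and so it vanishes. Hence $f=0$, a contradiction.

Now \eqref{bil}, \eqref{maxreg} and the contraction principle give the solution and (a). Any limit of time translates of $G-\M_{\pi(G_0)}$ is a small solution on $(-\infty,0]$, which vanishes by \eqref{bil} and \eqref{maxreg}. The same applies to $h$, and (b) follows. Finally, (c) is Duhamel's formula, with \eqref{bil} and \eqref{tail} for $\lv\ge R$ and with (a) for $\lv\le R$.
\end{proof}

\subsection{The cooling cycle}
A cycle depends on fixed constants $g_1,y_1,J_*$ and $\lambda<1$, and on a \emph{design} $(N,K,\delta)$. Let $N'=N+y_1$. Put $g(y)=1$ on $[0,N]$ and $g(y)=g_1$ on $(N,N']$. For $G(y,\xi,J,w)$ with $\xi\in\R$ we solve
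\begin{equation}\label{model}
\partial_yG+w_1\partial_\xi G=\bar Q_{g(y)}(G,G)\quad\text{in }\B(y)=\{J\le K^3,\ |w|_\infty\le K\lambda^{y/2N'}\},
\end{equation}
with $G=0$ outside the box $\B(y)$. The next cycle has $K'\in\{K,\lambda^{-1/2}K\}$. It starts from the restriction to its own box of
\begin{equation}\label{jump}
\lambda^{3+\gamma}e^{-\delta}\,(G\one_{J\le J_*})\big(N',\ \lambda e^{-\delta}\xi,\ \lambda^{2+\e}e^{-\delta}J,\ \lambda w\big).
\end{equation}

First consider nonnegative states on $\B(0)$ which do not depend on $\xi$. Let $\U_K$ be the set of those with $\pi(G)=(m,\vartheta,u)$ and
\[
|u|_\infty\le K-K^{1/4},\quad(m,\vartheta)\in V,\quad\|G-\M_u\|_{\beta,u}\le\eta_0,\quad\|G-\M_u\|_{\beta+1,u}\le B_0 .
\]
Let $\V_K$ be the set of those for which either $G\le K^{-6}$, or $\|G\|_{\beta,u}\le B_1$ for some $u$ with $|u|_\infty\ge K-3K^{1/4}$. States in $\U_K$ are being cooled, and states in $\V_K$ are being discarded. The set $V$ will be compact, so $\HH_K=\U_K\cup\V_K$ is weakly-$*$ compact.

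\begin{lemma}\label{cycle}
There are $g_1,y_1,J_*,\lambda,B_0,B_1,C_0$ and a compact set $V$ near $(1,1)$ such that the following holds for every small $\delta>0$, all $N\ge N(\delta)$ and all $K\ge K(N,\delta)$.

(a) Solutions starting in $\HH_K$ are bounded by $C_0$. The cycle maps $\HH_K$ into $\HH_{K'}$, together with all states in a uniform $L^\infty$-neighborhood of the image.

(b) If $G\in\U_K$ and $|u|\le2$, the image lies in $\U_{K'}$, and its mean velocity satisfies $|u'-u/\lambda|\le\frac14(\lambda^{-1}-1)$.

(c) Along any orbit in $\HH_K$, the derivative of $n$ cycles has $L^\infty$ operator norm at most $C_K(\lambda^{-1}e^{\delta/2})^n$.
\end{lemma}

\begin{proof}
\emph{Step 1: the ideal cycle.} Take $B_0$ large, and $g_1\ne1$ with $|g_1-1|$ much smaller than $\eta_0$. Then Lemma \ref{relax} applies to $\bar Q_{g_1}$ as well. For the gravity $g_1$, the function $\M$ is an anisotropic Gaussian at each height. By the $H$-theorem,
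\[
H_1:=\int\bar Q_{g_1}(\M,\M)\,\tfrac12(|w|^2+J^{2/3})=-\int\bar Q_{g_1}(\M,\M)\ln\M>0 .
\]
Let $\mathsf e=\frac12J_*^{2/3}$ be large, and let $\mathsf p\sim\mathsf e^{1/2}e^{-\mathsf e}$ be the mass of $\M$ in $J>J_*$. Put
\[
\lambda^{\kappa_1}=e^{-\mathsf p},\qquad y_1=\mathsf e\,\mathsf p/H_1.
\]
Start from a Maxwellian with $\vartheta=1+\mathsf h/\mathsf e$. Apply $\bar Q_{g_1}$ for the time $y_1$, and then \eqref{jump} with $\delta=0$ and no box. By Galilean invariance $u'=u/\lambda$, and $(m',\mathsf h')$ does not depend on $u$.

The energy per particle is $\frac52\vartheta$. To leading order as $\mathsf e\to\infty$, the first operation raises it by $m\mathsf e\mathsf p$. The cut removes the fraction $\mathsf pe^{\mathsf h}$ of the particles, each with energy $\mathsf e$. The rescaling multiplies the mass by $\lambda^{-\kappa_1}$ and changes $\vartheta$ by $O(\mathsf p)$. By \eqref{bil}, the first operation changes the mass and the energy in $J>J_*$ only by $o(\mathsf p)$. Hence
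\[
m'-m=\mathsf p\,[m(1-e^{\mathsf h})+o(1)],\qquad\mathsf h'-\mathsf h=\tfrac25\mathsf e^2\mathsf p\,[m-e^{\mathsf h}+o(1)],
\]
with errors small in $C^1$ near $(m,\mathsf h)=(1,0)$. There is a fixed point near $(1,0)$, with eigenvalues $1-\mathsf p(1+o(1))$ and $1-\frac25\mathsf e^2\mathsf p(1+o(1))$. Fix $\mathsf e$. Let $V$ be a small ball around the fixed point, for a norm in which the map is a contraction.

\emph{Step 2: $G\in\U_K$ and $|u|_\infty\le K\lambda^{1/2}-K^{1/4}$.} Omit the box at first. By Lemma \ref{relax}, $G(N)$ is within $o(1)$ of $\M_{\pi(G)}$ in $\|\cdot\|_{\beta,u}$ as $N\to\infty$. Since $|g_1-1|$, $1/\mathsf e$ and $\delta$ are small, the image has $(m',\vartheta')$ in the interior of $V$. It satisfies the two norm conditions with $\eta_0/2$ and $B_0/2$. For the second one we use Lemma \ref{relax}(c) and the lower bound for $\nu_0$ on $J\le J_*$.

In the same way a perturbation $h$ has an image $h'$ with
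\begin{equation}\label{three}
\begin{gathered}
|D\pi\,h'|\le\lambda^{-1}|D\pi\,h|+o(1)\|h\|_{\beta+1},\qquad\|h'\|_\beta\le C|D\pi\,h|+o(1)\|h\|_{\beta+1},\\
\|h'\|_{\beta+1}\le\tfrac12\|h\|_{\beta+1}+C\|h\|_\beta ,
\end{gathered}
\end{equation}
where the norms are centered at the mean velocities. The spectral radius of this system of inequalities tends to $\lambda^{-1}$ as $N\to\infty$.

The box only absorbs, so the pointwise bounds of Lemma \ref{relax}(c) persist. It acts at distance at least $K^{1/4}$ from $u$, where these bounds make $G$ and $h$ of size $O(K^{-1/4})$ in $\|\cdot\|_{\beta,u}$. By \eqref{bil}, \eqref{tail} and Gronwall's inequality, its effect in that norm tends to $0$ as $K\to\infty$ with $N$ fixed. So the image is well inside $\U_{K'}$ if $|u/\lambda|_\infty\le K'-2K'^{1/4}$. Otherwise it is well inside $\V_{K'}$, if $B_1$ is large. This also proves (b).

\emph{Step 3: the other states.} The sides of the box move at speed at least $K/CN$. A side crosses the $3K^{1/4}$-neighborhood of $u$ in time $O(NK^{-3/4})$. Since $\nu_0\le CK^\gamma$ in the box, \eqref{bil} shows that $\|G\|_{\beta,u}$ at most doubles during the crossing. After it, $G\le CK^{-\beta/4}\le K^{-7}$. For $G\le2K^{-6}$ we have $\bar Q_+\le CK^4\|G\|_\infty^2$. Because of the factor $\lambda^{3+\gamma}$ in \eqref{jump}, such states and their perturbations are contracted in $L^\infty$.

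Therefore $\V_K$ is mapped well inside $\{G\le K'^{-6}\}$; here the factor $e^{-\delta}$ in \eqref{jump} gives room when $K'=\lambda^{-1/2}K$. A state of $\U_K$ not covered by Step 2 obeys the bounds of that step until the crossing begins. It ends well inside $\V_{K'}$, whether or not the crossing is completed in this cycle. This proves (a). An orbit spends at most three cycles outside Step 2 and the contracting regime, so \eqref{three} gives (c).
\end{proof}

We fix a sequence of admissible designs $(N_l,K_l,\delta_l)$, $l\ge1$, with
\[
K_{l+1}=\lambda^{-1/2}K_l,\qquad N_l\le K_l,\qquad\delta_l\downarrow0,
\]
where $K_1$ is large and $\delta_1/|\ln\lambda|$ is small. We call $l$ the \emph{level}.

\subsection{Rigidity}
An \emph{ancient solution of level $l$} solves \eqref{model}, \eqref{jump} on all cycles $n\le0$. It has level $l-1$ up to some cycle and level $l$ afterwards, and either part may be absent. The last cycle may be incomplete.

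\begin{lemma}\label{compact}
Let $h_j$ be uniformly bounded and ancient, with the jumps \eqref{jump} multiplied by factors at most $1$. Suppose that in the boxes
\[
(\partial_y+w_1\partial_\xi+\nu_j)h_j=\K_jh_j+S_j,\qquad\K_jh=\bar Q_+(G_j,h)-G_j'\,\bar\nu(h),
\]
where $\nu_j\ge0$, $G_j$ and $G_j'$ are uniformly bounded. Suppose that the integrals of $|S_j|$ along characteristics over one cycle tend to $0$ uniformly. If $h_j\rightharpoonup0$, then $h_j\to0$ locally uniformly.
\end{lemma}

\begin{proof}
By the averaging lemma and Lemma \ref{weak}, $\sup_{J,w}|\K_jh_j|\to0$ in $L^1_{loc}(dy\,d\xi)$. Write Duhamel's formula over $L$ cycles. Its initial term is $O(\lambda^{3L})$. At each earlier time, the position of the characteristic is a nonconstant affine function of $w_1$. Integrating in $(J,w)$, we find that $\int|h_j|\,dJ\,dw\to0$ locally uniformly in $(y,\xi)$. By Lemma \ref{weak}, $\K_jh_j\to0$ locally uniformly. A second use of Duhamel's formula finishes the proof.
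\end{proof}

Fix a metric $\sum2^{-i}|\int(G-G')\varphi_i|$ for the weak-$*$ topology, with test functions $\varphi_i(\xi,J,w)$. A state is \emph{$\eta$-good} if each of its translates in $\xi$ is within $\eta$ of $\HH_K$.

\begin{proposition}\label{rigid}
For every $l$ and $A$ there is $\eta>0$ with the following property. An ancient solution of level $l$ with $0\le G\le A$, which is $\eta$-good at the start of every cycle, is independent of $\xi$ and is an orbit in the sets $\HH_K$.
\end{proposition}

\begin{proof}
Consider a sequence of such solutions with $\eta\to0$. By the averaging lemma and Lemma \ref{weak}, any weak limit of their translates is a solution, hence an orbit in the sets $\HH_K$. By Lemma \ref{compact} the convergence is locally uniform. So $G$ is within $o(1)$ of such an orbit on any bounded range of $\xi$ and of cycles. By Lemma \ref{cycle}(a), its value at each $\xi$ and each start of a cycle lies in $\HH_K$.

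Next, $G$ is smooth in $\xi$. Let $\mathsf m(a)$ be its modulus of continuity in $\xi$, over all times. A shift by at most $a$ in one cycle corresponds to smaller shifts in earlier cycles. The resulting difference solves an equation as in Lemma \ref{compact}. It is bounded by $\mathsf m(a)$ and is $O(a)$ as a distribution. If $\mathsf m(a)/a$ were unbounded, we could divide by $\mathsf m(a)$, translate to a point where the supremum is nearly attained, and contradict that lemma. So $\partial_\xi G$ is bounded. The same argument applies in turn to each derivative.

Let $d_j=\sup|\partial_\xi^jG|$ over the starts of all cycles. Differentiating \eqref{model} and \eqref{jump} gives
\[
d_j\le C\lambda^jd_j+C_j\sum d_{j_1}\cdots d_{j_i},
\]
where $i\ge2$, $j_1+\dots+j_i=j$, and $C$ does not depend on $j$. Take $j\ge3$ with $C\lambda^j\le\frac12$, and interpolate between $d_1$ and $d_j$. We get $d_j\le Cd_1^j$, and then $d_2\le Cd_1^2$. Since the oscillation of $G$ on bounded intervals is $o(1)$, this forces $d_1=o(1)$.

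At a fixed $\xi$, the function $\partial_\xi G$ solves the linearized homogeneous equation with the source $-w_1\partial_\xi^2G=O(d_1^2)$. It gains the factor $\lambda e^{-\delta}$ at each jump. Over $L$ cycles, Lemma \ref{cycle}(c) gives
\[
d_1\le\big(C_le^{-\delta_lL/2}+o(1)\big)d_1+C_Ld_1^2 .
\]
Choosing $L$ large and then $\eta$ small, we conclude that $d_1=0$.
\end{proof}

\section{The Wall and the Potential}\label{S4}

\subsection{Pulses}
A \emph{program} assigns a level $l(n)$ to each cycle $n\ge n_0$. It starts with level $1$ and increases by unit steps. Each level comes with a partition $(y_i)$ of $[0,N']$ which contains $N$ and has mesh $\Delta_l$. Set
\[
c_n=\lambda^n,\qquad\tau_n=\exp\Big(-\sum_{0\le j<n}\delta_{l(j)}\Big),
\]
where $l(j)=1$ for $j<n_0$. We require that $l(n)\to\infty$, so that $\tau_n=e^{-o(n)}$. We also require that $n_0$ is so large, and the growth so slow, that $\tau_n\le e^{-\sqrt n}$ and all constants attached to the level $l(n)$ are at most $\ln n$.

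Cycle $n$ occupies an interval $I_n$ of the $s$-axis, made of alternating \emph{pulses} and \emph{gaps}. The pulse belonging to $[y_i,y_{i+1}]$ has length $\tau_n(y_{i+1}-y_i)$ and gravity $c_n^{1-\e}\tau_n^{-1}g(y)$. On it, $\psi$ solves
\[
\varkappa\bar v_1^2+\varrho^{-1}\bar v_2^2\sin\psi=g,
\]
so that $\Phi=0$ there. This $\psi$ is cut off smoothly in the adjacent gaps. In a pulse we use $dy=ds/\tau_n$ and
\begin{equation}\label{scale}
\hat F=c_n^{3+\gamma}\tau_nF,\qquad\hat z=\frac z{c_n^{1+\e}\tau_n},\qquad\hat q=\frac q{c_n},\qquad\xi=\bar v_1\,\frac{s-t-\mathsf t}{c_n\tau_n}.
\end{equation}
Here $\mathsf t$ is an arbitrary \emph{offset}. Let $\hat w$ be the value of $(v_1-\bar v_1,v_2-\bar v_2)/c_n$ for the given label at $z=q=0$. Both $\hat w$ and the factor $\bar v_1$ in \eqref{scale} are evaluated at the start of the cycle. The action $J$ is computed from $(\hat z,\hat q)$, and has the unit $c_n^{2+\e}\tau_n$. A bounce takes a time of order $c_n^\e$ in $y$. The change of units from $n$ to $n+1$ is asymptotically \eqref{jump}.

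\subsection{Filters}
The gap after a pulse must impose the box $\B(y_i)$ of the next pulse. The last gap of a cycle must impose $J\le J_*$ and the first box of the next cycle. Each gap contains five \emph{filters}, one for the action and one for each side of the box in $\hat w$.

In a filter we measure time in the unit $t_n=\tau_ne^{-n^{2/3}}$, and acceleration in the unit $g_n^*$ defined by $(g_n^*)^2t_n^3=c_n^{2+\e}\tau_n$. Then the unit of action is unchanged, and $g_n^*=c_n^{1+\e/2}e^{o(n)}$. Each filter has a \emph{rank} $\rho$. The ranks of successive filters run cyclically through $2,\dots,\lfloor\ln\ln n\rfloor$. Put $L=(\ln n)^\rho$, so that $L\le n^{1/10}$.

\smallskip
\emph{Action filter for $J\le J_0$.} Let $\chi(\mathsf s)$ rise smoothly from $0$ to $\chi_0$ on an interval of length $\ln\ln n$, stay constant on an interval of length $L$, and return to $0$ in the same way. Put $\mathsf R=\exp\int\chi$. Define the time by $\mathsf R^2d\mathsf s$, and take $\psi=0$ and the gravity $\mathsf R^{-3}$. With $z=\mathsf R\zeta$, the equation $\ddot z=-\mathsf R^{-3}$ becomes
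\begin{equation}\label{well}
\zeta''=-1+(\chi^2-\chi')\zeta,\qquad\zeta\ge0 .
\end{equation}
This is a well of finite depth. We choose $\chi_0$ so that the separatrix on the plateau has action $J_0$.

\smallskip
\emph{Velocity filter for $\pm\hat w_j\le K_0$.} Take $\psi$ constant if $j=2$. If $j=1$, take $\psi$ affine and vanishing at the middle of the filter. Choose its size, of order $g_n^*/c_n$, so that the label terms in \eqref{flow} equal $\mp\hat w_j+o(1)$ in the present units. At time $\mathsf s\in[-e^L,e^L]$ take the gravity $K_0+n\varphi(\mathsf se^{-L})$. Here $\varphi$ is smooth, even and increasing on $[0,1]$, with $\varphi(x)=x^2$ near $0$ and $\varphi=1$ for $|x|\ge1$. A particle then feels the gravity
\begin{equation}\label{dip}
K_0\mp\hat w_j+o(1)+n\varphi(\mathsf se^{-L}).
\end{equation}
The term $o(1)$ varies only by $O(t_ne^L)$ during the filter.

\smallskip
Pulses and filters are joined by \emph{ramps} of length $\tau_ne^{-\sqrt n}$, on which $\ln g$ is interpolated smoothly. The function $\psi$ of a velocity filter is continued through the adjacent ramps. Every cutoff of $\psi$ is made on a further interval of the same length, on which $g$ has the size that it has in a pulse.

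The interval $I_{n_0}$ begins at $s=0$. Before its first pulse we place a stretch of length $\ell_0=c_{n_0}^{1/2}\tau_{n_0}$ with the gravity of that pulse, followed by a gap which imposes $\B(0)$. The gravity is switched on smoothly in $s<0$.

The gaps of cycle $n$ have total length $o(\tau_n)$. Hence $s_*=\sum|I_n|$ is finite and tends to $0$ as $n_0\to\infty$. On $I_n$, each fixed derivative of $g$ and $\psi$ is $O(c_n^{\e/2}e^{o(n)})$. In particular $\iota\le c_n^{1/5}$. We set $g=\psi=0$ for $s\ge s_*$. Then \emph{$\Omega$ and $\Phi$ are $C^\infty$}, and the deformation and $\Phi$ tend to $0$ in $C^\infty$ as $n_0\to\infty$.

\begin{lemma}\label{filter}
Fix $E$, $j$ and a bound for the level and for the number of pulses in a cycle, and let $n\to\infty$. Call a trajectory bounded at a pulse if $|\hat w|+J\le E$ there. During such a pulse, $J$ changes by $o(1)$ and $d\xi/dy=\hat w_1+o(1)$. Outside a set of trajectories of measure $o(1)$ for $d\hat w\,d\hat z\,d\hat q$, the following holds.

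(a) A trajectory which lies in the set imposed by a gap keeps its $J$ and $\xi$ across the gap, up to $o(1)$.

(b) A trajectory which is bounded at two pulses at most $j$ cycles apart lies in all the sets imposed between them.
\end{lemma}

\begin{proof}
All actions in this proof are at most $\exp(Cn^{1/10})$. For these, the error terms in \eqref{flow} are of relative size $c_ne^{o(n)}$ in a pulse and $O(c_n^\sigma)$ in a filter. There are $O(c_n^{-\e})$ bounces in a pulse, and filters have length $e^{o(n)}$ in their units. In ramps the only further error is $\iota^2z$, whose accumulated effect is $O(\iota^2)$. So all these errors are exponentially small, and we may consider $\ddot z=-\mathsf g$, where $\mathsf g$ includes the label terms. The statements on $\xi$ follow from the equation for $\dot s$ and the shortness of the gaps. We discard a set of small measure near $J=0$.

With $H=\frac12q^2+\mathsf gz$ we have, also across reflections,
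\[
\frac d{dt}\ln J=-\frac{\dot{\mathsf g}}{2\mathsf gH}\,\frac d{dt}(zq).
\]
The quotient $|zq|/H$ is bounded by a multiple of the bounce period $t_b$. Integration by parts bounds the change of $\ln J$ by
\begin{equation}\label{adiab}
C\sup t_b\,\Big(\sup|(\ln\mathsf g)'|+\int|(\ln\mathsf g)''|+\int|(\ln\mathsf g)'|^2\Big).
\end{equation}
In a ramp $t_b\le t_n\exp(Cn^{1/10})$, so \eqref{adiab} is $o(1)$.

In a filter of rank $\rho$, in either direction of time, the equations of motion give
\begin{equation}\label{crude}
\ln(2+J_{\rm out})\le C\ln(2+J_{\rm in})+C(\ln n)^\rho .
\end{equation}
Call $J$ \emph{moderate} for this filter if $\ln(2+J)\le(\ln n)^{\rho-1/2}$. We claim the following, outside a set of small measure. A trajectory with moderate action at both ends satisfies the condition of the filter. Conversely, a trajectory which enters with moderate action and satisfies the condition keeps its action up to a factor $1+o(1)$.

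For a velocity filter, discard the labels for which the minimum of \eqref{dip} lies in $(-\frac1n,\frac1n)$. If the minimum is at least $\frac1n$, then \eqref{adiab} is $o(1)$. Suppose that it is at most $-\frac1n$. On the interval where $\mathsf g<0$, the velocity $q$ increases by at least $e^L/Cn^2$. So $|q|\ge e^L/Cn^2$ at one end of that interval. But $H$ decreases before the interval and increases after it. Hence the action is not moderate at one end of the filter.

For an action filter, moderate actions give $|\zeta|+|\zeta'|\le e^{o(L)}$ at both ends of the plateau. There $x=\zeta-\chi_0^{-2}$ solves $x''=\chi_0^2x$, and the energy $x'^2-\chi_0^2x^2$ is conserved. A trajectory outside the well reflects at most once. So there is an interval of length at least $L/2$ without reflection, at whose ends $|x|+|x'|\le e^{o(L)}$. It follows that $|x'^2-\chi_0^2x^2|\le e^{-\chi_0L/3}$, which defines a set of area $o(1)$. For the trajectories in the well, discard a small neighborhood of the separatrix. To the others the classical adiabatic theorem for one degree of freedom \cite{Arn} applies on both flanks of \eqref{well}. This proves the claim, and with it (a).

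For (b), note that the filters between the two pulses have distinct ranks. Take the one of highest rank. By \eqref{crude}, used forward from the first pulse and backward from the second, the action is moderate at both its ends. So the claim applies. If it is a velocity filter, it preserves the action, and we delete it from the list. If it is an action filter, the action is bounded at both its ends, and we split the list there. Now argue by induction on the number of filters.
\end{proof}

\section{Blow-up}\label{S5}

Let $\mathsf M$ be a smooth compactly supported function of $(J^{2/3},w)$, even in $w$, which satisfies the conditions of $\U_K$ strictly. We may assume that $K=K_1$ is much larger than its support. In the variables of cycle $n_0$, with offset $0$ and a parameter $|\alpha|\le2$, we take
\begin{equation}\label{data}
\hat f_0=\chi_1(\xi/n_0)\,\chi_2(n_0\hat z)\,\mathsf M(J,\hat w-u),\qquad u=(\xi/n_0-4K,\ \alpha).
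\end{equation}
Here $\chi_1$ is a cutoff supported in $(0,8K)$ and equal to $1$ on $[K,7K]$. The cutoff $\chi_2$ vanishes near $0$ and equals $1$ on $[1,\infty)$. As $n_0\to\infty$, the mass and entropy of $f_0$ tend to $0$. Every local limit of $\hat f_0$, restricted to $\B(0)$, is an element of $\HH_K$. We let $F_0=f_0$ or $F_0=\mu_E+f_0$.

The a priori assumption will be built into the equation. Fix a large $k$, then a large $A_0$, then a small $T$, and take $n_0$ so large that $s_*\le T/4$. Let $\bar v(x)$ be a smooth field tangent to $\partial\Omega$, with $|\bar v|\le2$, which has the components $(\bar v_1,\bar v_2,0)$ for $|s|\le\frac1{10}$, $z\le\frac12$. Given $m>n_0$, let $\varsigma=c_n^{1/10}$ over $I_n$ for $n<m$, and $\varsigma=c_m^{1/10}$ from $I_m$ on. Put
\[
d=\big(|v-\bar v|^2+(z+\varsigma)^2\big)^{1/2}\quad\text{in }\mathcal D=\{t/2\le s\le2t+\ell_0,\ z\le\tfrac15\}.
\]
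Outside $\mathcal D$, let $d$ be the maximum of $\frac1{10}$ and the same expression, with $\varsigma=0$ where it is not defined. Set
\[
W=A_0e^{-(3/4-t)\E}d^{-k},\qquad\tilde F=\min(F,W).
\]
Let $\chi_m(x)$ be $0$ over $\bigcup_{n\ge m}I_n$, for $z\le1$, and $1$ elsewhere. By Lemma \ref{local} there is a unique solution on $[0,T]$ of
\begin{equation}\label{mod}
F_t+v\cdot\nabla_xF-\nabla\Phi\cdot\nabla_vF=\chi_m\big[Q_+(\tilde F,\tilde F)-\nu(\tilde F)F\big],\qquad F(0)=F_0,
\end{equation}
with \eqref{BC}. We shall prove that $F\le W$, and all estimates will be uniform in $m$ and $\alpha$.

On bounded sets of the variables \eqref{scale}, $W$ is much larger than $c_n^{-3-\gamma}\tau_n^{-1}$ inside $\mathcal D$, while $F=O(1)$ outside $\mathcal D$. The pulses lie outside $\mathcal D$ when $t$ is near $0$ or $T$. So neither the truncation nor the ends of the time interval affect the limits taken below. We extend $F$ by $0$ for $t\notin[0,T]$.

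\subsection{$L^1\cap L^r\cap L^\infty$ estimate}
Let $D=|w|+(|q|+z)^{1/(1-\e)}$. We follow the trajectories on which $D$ stays below a small fixed constant for $0\le s\le3T$. For such a trajectory let $\sG_n$ be the supremum, over all time translations and all $s'\in I_n$, of
\[
\int_{I_n\cap\{s\le s'\}}\exp\Big(-\int_s^{s'}\nu(\tilde F)\,dt\Big)Q_+(\tilde F,\tilde F)\,dt .
\]
Let $\sG_{n_0-1}$ be the corresponding supremum of the initial values and of the inflow at $s=0$. These functions are free, and $F\le\sF:=\sum_{j\le n}\sG_j$ on $I_n$.

Put $\tau(b)=\tau_j$ for $c_{j+1}<b\le c_j$. We shall prove by induction that
\begin{equation}\label{Hn}
\begin{gathered}
\|\sG_n\|_\infty\le A_{l(n)}c_n^{-3-\gamma}\tau_n^{-1},\qquad\|\sG_n\one_{|w|\le b}\|_1\le\Theta_n(b)\,b^{\kappa_1}\quad(0<b\le1),\\
\|\sG_n\one_{\max(D,c_n)\ge b}\|_r\le\Theta_n(b)\,\tau(b)^{-1/r'}b^{-\kappa}\quad(c_n\le b\le1),
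\end{gathered}
\end{equation}
where $\Theta_n(b)=A_{l(n)}\min(b/c_n,c_n/b)^{\sigma_1}+\tau_n^{\sigma_1}$. The exponent $\sigma_1$ and the increasing constants $A_l$ are chosen below. Apart from an additive constant, $\sG_{n_0-1}$ satisfies these bounds if $A_1$ is large.

Let $I$ be a cycle $I_n$, with $c=c_n$, or the final interval $I_\infty=[s_*,3T]$, with $c=0$. A trajectory has \emph{size} $a$ if $\max(D,c)\sim a$. By \eqref{flow} this notion makes sense on all of $I$, and Lemma \ref{cross} applies to trajectories of size at most $a$ with
\begin{equation}\label{Gamma}
\Gamma=Ca^{1-\e}\varpi(a)^{1/5},\qquad\varpi(a)=c/a+a .
\end{equation}
Summing \eqref{Hn} over the cycles up to $n$ gives on $I_n$
\begin{equation}\label{XY}
\|\sF\one_{\max(D,c)\ge a}\|_r\le X(a)a^{-\kappa},\qquad\|\sF\one_{|w|\le a}\|_1\le Y(a)a^{\kappa_1},
\end{equation}
with $Y=C_lA_l$ and $X=C_lA_l\tau(a)^{-1/r'}$, where $l=l(n)$. It also gives $\hat F\le CA_l$. Since the levels grow slowly, \eqref{XY} holds as well with
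\begin{equation}\label{XYall}
X(a)=Y(a)=Ca^{-\sigma_0}.
\end{equation}
Here $C$ is independent of the program and of $T$, and $\sigma_0$ is as small as we wish, by the choice of $\delta_1$. Let $\N(a)=Y(a)+|I|^{1/r'}X(a)$. On a cycle, $\N$ is bounded in terms of the level.

Classify collisions by the larger size $a$ of the two parents and by their relative speed $R$. A collision is \emph{far} if $\max(a,R)\ge R_0c$.

\begin{lemma}\label{far}
Assume \eqref{XY} on a cycle $I$. Let $\sG$ be the part of the gain due to far collisions, and put
\[
\mathsf r(b)=R_0^{-\sigma}\min(b/c,c/b)^\sigma+|I|^\sigma.
\]
With constants depending on $l$ and $A_l$, but with $\sigma$ independent of them and of $\sigma_1$,
\[
\|\sG\|_\infty\le C\,\mathsf r(c)\,c^{-3-\gamma}\tau_n^{-1},\quad\|\sG\one_{\max(D,c)\ge b}\|_r\le C\,\mathsf r(b)X(b)b^{-\kappa},\quad\|\sG\one_{|w|\le b}\|_1\le C\,\mathsf r(b)Y(b)b^{\kappa_1}.
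\]
Far partners contribute at most $C\mathsf r(c)$ to $\int\nu(\tilde F)\,dt$ along a trajectory of size $c$. On $I_\infty$, under \eqref{XY} and \eqref{XYall}, the $L^r$ and $L^1$ bounds hold for the whole gain, with $CT^\sigma$ in place of $C\mathsf r(b)$.
\end{lemma}

\begin{proof}
Let $d_I=|I|^{1/(100k)}$. In Steps 1 to 4 we assume $a\le d_I$. Note that $R\le Ca^{1-\e}$.

\emph{Step 1: integrals along a trajectory.} If $Z$ has size at most $a'$, where $a'\ge a$, then \eqref{LS} gives
\begin{equation}\label{K1}
\int_I\int_{\text{size}\le a,\ P\le R}P^2\sF\,dv\,ds\le CYa^{\kappa_1}\big(a'^{\,1-\e}\varpi(a')^\sigma+R\big).
\end{equation}
If $Z$ has size at most $Ca$, then
\begin{equation}\label{K2}
\begin{split}
\int_I\int_{\text{size}\sim a,\ |v-v_Z|\sim R}R^\gamma\sF\,dv\,ds&\le C\N\min(a/R,R/a)^\sigma\varpi(a)^\sigma,\\
\int_I\int_{\text{size}\sim a,\ |v-v_Z|\le Ca}\frac{a^{1+\gamma}\,\sF}{|v-v_Z|}\,dv\,ds&\le C\N\varpi(a)^\sigma .
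\end{split}
\end{equation}
For $R\lesssim a$ these follow from \eqref{LSr}. For $R\gg a$ we have $P\sim R$. We then use \eqref{K1}, the identity $\kappa_1+1-\e=2-\gamma$, and the bound $R/a^{1-\e}\le C(R/a)^\sigma a^{\e\sigma}$. This also proves the statement on $\nu$.

\emph{Step 2: the $L^\infty$ bound.} For $R\lesssim a$, use \eqref{Carl} and the second line of \eqref{K2}, with the other parent in $L^\infty$. For $R\gg a$, put the parent nearer to $v$ in $L^\infty$. The difference of the parents is almost normal to the wall, so the farther one has $P\sim R$ relative to $v$. By \eqref{K1} with $a'=R$, the gain is at most $C\|\sF\|_\infty Y(a/R)^{\kappa_1}\varpi(R)^\sigma$.

\emph{Step 3: the $L^1$ bound.} The outgoing velocity has a bounded density on a sphere of diameter $R$. It falls in the tube $|w|\le b$ with probability at most $C\min(1,b/R)^{3/2}$, and only if both parents have $|w|\le C(b+R)$. Apply \eqref{K2} along the trajectory of the smaller parent. The resulting mass is at most
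\[
CY\min(a,b+R)^{\kappa_1}\min(1,b/R)^{3/2}\,\N\min(a/R,R/a)^\sigma\varpi(a)^\sigma .
\]
Since $\kappa_1<\frac32$, this is at most $CY\N b^{\kappa_1}\varpi(a)^\sigma$ times positive powers of $\min(a/R,R/a)$ and $\min(a/b,b/a)$.

\emph{Step 4: the $L^r$ bound.} Let $v$ have size $b$. Let $v'$ be the parent of size $a$, and let $|v-u'|\sim\rho$.

If $\rho\ll b$ or $R\ll a$, then the parent nearer to $v$ has size $\sim b$, and the farther one has size $\sim a\gtrsim b$. For a fixed farther parent, the gain is $R^\gamma$ times an average over the nearer one, and this average is bounded on $L^1$ and on $L^\infty$. Use H\"older's inequality, with \eqref{K2} along the trajectories of $v$ and of the nearer parent. We get the bound
\[
CX(b)b^{-\kappa}\N\min(a/R,R/a)^\sigma\varpi(a)^\sigma.
\]

Now let $\rho\gtrsim b$ and $R\gtrsim a$, and let $P$ refer to the two parents. On the part of the plane $E$ which occurs,
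\[
S:=\int_E(R/P)^{2/(r-1)}dS\le Ca^2R/\rho .
\]
Indeed, for $R\sim a$, $P$ is comparable to the distance from a plane through $u'$, and $E$ is at distance $\rho$ from $u'$. For $R\gg a$ we have $P\sim R$. Since $q^2\le Ca$, the parents lie in a straight tube of radius $Ca$. When $\rho\gg a$, the plane $E$ meets this tube at an angle $\sim\rho/R$. When $\rho\lesssim a$, the area is at most $CaR$.

Next let $\mathsf K$ be the integral of $e^{-\int\nu}\int\tilde F(u')\,du'$ along the trajectory of $v$, over the parents $u'$ which occur. The damping gives $\mathsf K\le C\rho^{-\gamma}$. Moreover $(v-u')\cdot(v'-u')=|v-u'|^2$. So if $\rho^2/R\gg a$, the slopes of $v$ and $u'$ differ by at least $\rho^2/CR$. Then \eqref{K1} with $a'=\rho$ gives
\[
\mathsf K\le C\rho^{-\gamma}Y(a/\rho)^{\kappa_1}(R/\rho)^2.
\]
If $\rho^2/R\lesssim a$, this inequality follows from the damping bound. Combining the two bounds,
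\[
\mathsf K\le C\rho^{-\gamma}\big[Y(a/\rho)^{\kappa_1}(R/\rho)^2\big]^{1/3}.
\]

By \eqref{Carl} and H\"older's inequality, the gain on one trajectory is at most
\[
CR^{\gamma-1}\rho^{-1}(S\mathsf K)^{1/r'}\Big(\int_I\int\sF(u')\int_E\sF(v')^r\frac{P^2}{R^2}\,dS\,du'\,ds\Big)^{1/r}.
\]
Integrate the $r$-th power over all trajectories. For fixed $u'$, the measure $dv\,dS(v')$ projects to at most $C\rho^3R^{-1}dv'$. Then apply \eqref{K1} along the trajectory of $v'$. The $L^r$ norm is at most
\begin{multline*}
CR^{\gamma-1}\rho^{-1}(S\mathsf K)^{1/r'}\Big[\Big(\frac\rho R\Big)^3Ya^{2-\gamma}\Big(\frac Ra\Big)^\sigma\varpi(a)^{\e\sigma}\Big]^{1/r}X(a)a^{-\kappa}\\
\le CX(a)Y\rho^{-\kappa}\Big(\frac\rho R\Big)^{e_1}\Big(\frac aR\Big)^{e_2-\sigma}\varpi(a)^{\e\sigma/r},
\end{multline*}
where
\begin{equation}\label{exponents}
e_1=1+\frac{\gamma-\e}r-\frac{2+\kappa_1}{3r'},\qquad re_2=4+\e-\gamma-(1+\gamma)r+\frac{(r-1)\kappa_1}3 .
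\end{equation}
For $0\le\gamma\le\frac12$ we have $e_1>0.07$ and $re_2>0.02$.

All the bounds of Steps 2 to 4 decay like a power of the ratios of the scales involved. They can therefore be summed, and the slow variation of $X$ and $Y$ is harmless. The term $c/a$ in $\varpi$ gives the first term of $\mathsf r$, and the term $a\le d_I$ gives the second. On $I_\infty$, the factor $a^\sigma$ also absorbs $\N\le Ca^{-\sigma_0}$.

\emph{Step 5: the remaining collisions.} Here one parent has $d\gtrsim d_I$, and $\tilde F\le W$ gives
\[
Q_+\le C|I|^{-1/100}\int\tilde F(u')|v-u'|^{-1}du'.
\]
If also $d(u')\gtrsim d_I$, the gain is at most $C|I|^{1/2}$. Otherwise its mass in $|w|\le b$ is at most $C|I|^{1/2}b^{3/2}$. Parents $u'$ of size $\gtrsim b$ contribute at most $C|I|^{1/2}X(b)b^{-\kappa}$ pointwise, by \eqref{LSr}. With $b=c$ this gives the $L^\infty$ bound. For parents of size $\ll b$ we have $|v-u'|\gtrsim b$. The damping and H\"older's inequality then bound the $L^r$ norm by $C|I|^{1/r-1/100}b^{-1-\gamma}$, and $1+\gamma<\kappa$. These partners contribute $O(|I|^{1/2})$ to $\int\nu\,dt$.
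\end{proof}

We fix $\sigma_1=\sigma/2$, with the $\sigma$ of this lemma.

\subsection{Convergence to the averaged equation}
A \emph{box collision} is a collision in a pulse whose two parents lie in the box $\B(y_i)$ of that pulse. We write $o_\Delta(1)$ for a quantity which tends to $0$ with the mesh $\Delta$, for fixed $l$ and $A_l$.

\begin{lemma}\label{limit}
Take a sequence of programs, solutions, offsets and cycles $n\to\infty$. Suppose that the cycles in $[n/2,n]$ have level $l-1$ or $l$, with fixed partitions of mesh at most $\Delta$. Suppose that \eqref{Hn} holds up to some point of $I_n$. Then, up to that point:

(a) The gain from all other collisions satisfies \eqref{Hn} for large $n$, with $o_\Delta(1)$ in place of $A_l$ and $\frac12\tau_n^{\sigma_1}$ in place of $\tau_n^{\sigma_1}$.

(b) Along a subsequence, $\hat F\rightharpoonup G(y,\xi,J,w)$ on the cycles $n,n-1,\dots$. The restriction of $G$ to the boxes solves \eqref{model} and \eqref{jump}, with an error whose integral along each characteristic over a cycle is $o_\Delta(1)$. It is ancient, or it starts from an element of $\HH_K$.

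(c) If $G\le C_0+1$ and $\Delta$ is small, then for large $n$ the gain of $\hat F$ from box collisions in $I_n$ is at most $C_l'$ along every characteristic with $|\xi|\le1$ at some pulse. The constant $C_l'$ does not depend on $A_l$ or $\Delta$.
\end{lemma}

\begin{proof}
\emph{Step 1: proof of (a).} Far collisions are negligible as $R_0\to\infty$, by Lemma \ref{far}. Fix $R_0$ and consider the others. In the gaps, \eqref{LS} holds with $\Gamma+R=o(c_n^{1-\e})$.

Suppose that in a pulse one parent has $|\hat w|+J\ge E$, with $E$ large. Then all three particles have $J\gtrsim E$, and so they reflect at most $1+Cc_n^{-\e}E^{-1/3}$ times. Between reflections the difference of their slopes varies by $o(c_n^{1-\e})$. The second statement of Lemma \ref{cross} thus gains a factor $CE^{-1/3}+o(1)$. In both cases the proof of Lemma \ref{far} shows that the contribution is negligible, as $n\to\infty$ and then $E\to\infty$. The same holds for the loss term.

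It remains to consider collisions in pulses between bounded trajectories. Take a bounded trajectory outside $\B(y_i)$. By Lemma \ref{filter}(b), unless it is exceptional, it was not bounded at any earlier pulse of the last $j$ cycles. The gain from older cycles is at most $CA_l\lambda^{3j}$. Hence $\hat F$ is negligible on it at the start of the pulse, and is $o_\Delta(1)$ during the pulse. The exceptional trajectories have measure $o(1)$ and do not depend on $t$. Their contribution along any trajectory is $o(1)$, by \eqref{LSr} and Lemma \ref{weak}. This proves (a).

\emph{Step 2: smoothing in $\xi$.} In a pulse $\Phi=0$, so the path of a particle does not depend on its speed. Along a given path,
\[
\xi=\xi_0+\xi_1(y)+\upsilon\,\mathsf L(y),
\]
where $\upsilon=(2^{-1/2}-|v|^{-1})/c_n$ and $\mathsf L'\sim1$. Let $f$ be constant along characteristics and supported on bounded trajectories; it may now depend on $\xi$. Put $\mathcal Tf=\int f\varphi\,d\hat w\,d\hat q$, where $\varphi$ is a product of test functions of the speed and of the direction.

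Take the Fourier transform in $\xi$, with dual variable $\eta$. For each path, Plancherel's theorem in $\upsilon$ gives
\[
\int\Big|\int e^{-i\eta\upsilon\mathsf L(y)}f\,d\upsilon\Big|^2dy\le C|\eta|^{-1}\int|f|^2d\upsilon.
\]
By the Cauchy--Schwarz inequality over directions, $\mathcal T$ is bounded from $L^2$ to $L^2_{y,\hat z}H^{1/2}_\xi$, uniformly in $n$. The adjoint $\mathcal T^*$ is integration along characteristics. So $\mathcal T^*\mathcal T$ gains one derivative in $\xi$, and
\begin{equation}\label{maximal}
\big\|\sup_\xi|\mathcal T^*\mathcal Tf|\big\|_{L^2}\le C\|f\|_{L^2}.
\end{equation}

\emph{Step 3: proof of (b).} By Step 1, on bounded sets $\hat F$ is the sum of a uniformly small function and a solution of the transport equation with a bounded source. By Step 2, its velocity averages are uniformly continuous in $\xi$ as elements of $L^2_{loc}$. We may therefore mollify in $\xi$, and then fix $(\xi,\hat w)$.

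In the fast time $c_n^{-\e}y$ the equation tends to that of the bouncing flow $U_t$, and the source tends to $0$. The averaging lemma, with $dz/ds$ as the velocity, shows that on fast time intervals of fixed length the $\hat q$-averages are close in $L^2$ to those of exact solutions of this flow.

Let $\mathcal A$ be such an average, with a cutoff near $\hat z=0$. By the same lemma, the operator $\int_0^1U_{-t}\mathcal A^*\mathcal AU_t\,dt$ is compact. The bounce frequency is strictly monotone in $J$, so the only eigenvectors of $U_t$ are the functions of $J$. By the RAGE theorem, we may replace $\hat F$ by its orbit average in all velocity averages, with an error $o(1)$ in $L^2_{loc}$. The moments of the orbit average are equicontinuous in $y$.

Hence the velocity averages of $\hat F$ converge in $L^2_{loc}(dy\,d\xi\,d\hat z)$ to those of a function $G(y,\xi,J,w)$. By Lemma \ref{weak}, the gain and the collision frequency from bounded parents converge strongly. So $G$ solves the averaged equation in each pulse. Lemma \ref{filter} and Step 1 show that a gap multiplies $G$ by the indicator of the set it imposes. Parents outside $\B(y)$ contribute $o_\Delta(1)$. If $n-n_0$ stays bounded, the initial state is a limit of \eqref{data}. This proves (b).

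\emph{Step 4: proof of (c).} We iterate Duhamel's formula, as is done for large amplitudes in \cite{DW,WW,DKL}. Up to a small error, $\hat F$ is bounded by the sum of the box gains of the previous cycles, the $j$-th last one with weight $\lambda^{3j}$. Box parents which are bounded by $M$ produce at most $C_lM^2$ in a cycle.

By the strong convergence in Step 3, on each pulse $\hat F\le M_1+f_1$ in the box. Here $M_1$ depends only on $l$, and $f_1$ is constant along characteristics and tends to $0$ in $L^2_{loc}$. Insert this bound for the parents. By Lemma \ref{weak} and \eqref{maximal}, $\hat F\le M_2+f_2$, where the supremum of $f_2$ over bounded $\xi$ tends to $0$ in $L^2$. Since $f_2$ is bounded, that supremum also tends to $0$ in $L^r$. Insert the new bound. By Lemma \ref{weak} and \eqref{LSr}, the contribution of $f_2$ along every characteristic tends to $0$. The constants $M_1$ and $M_2$ involve neither $A_l$ nor $\Delta$.
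\end{proof}

The gain from box collisions is supported in a bounded set of $(J,\hat w)$ which depends only on $l$. We now choose $A_l$ so that any function bounded by $C_l'$ and obtained by integrating a bounded source on such a set over the pulses satisfies \eqref{Hn} with $A_l/4$. This choice is independent of $\Delta$, because Step 4 bounds the contribution of each pulse by a constant times its length, plus $o(1)$. Let $\eta_l$ be given by Proposition \ref{rigid} for the bound $CA_l$.

The \emph{state} at cycle $n$ is the function $\hat F$ at the start of its first pulse.

\begin{proposition}\label{induction}
Given any numbers $\eta_l'>0$, there is a program, with $n_0$ arbitrarily large, such that for all $m$, $\alpha$ and $n_0\le n<m$ the following holds. The bounds \eqref{Hn} are valid. For every offset, the states at cycles $n$ and $n+1$ are within $\eta_{l(n)}'$ of an element of $\HH_K$ and of its image under the cycle.
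\end{proposition}

\begin{proof}
We may assume $\eta_l'\le\min(\eta_l,\eta_{l+1})$. Suppose that the cycles in $[n/2,n]$ have level $l-1$ or $l$, and that their states after cycle $n_0$ are $\eta_l$-good. Suppose also that \eqref{Hn} holds for the cycles before $n$. We claim that the conclusion holds at $n$, provided that the meshes are small and $n$ is large, in terms of $l$, $\eta_l'$ and the partitions only.

The norms in \eqref{Hn} depend continuously on the point at which the integral defining $\sG_n$ is stopped. So we may assume \eqref{Hn} up to some point of $I_n$, and it is enough to improve it. Take any sequence as in Lemma \ref{limit}, with limit $G^\Delta$, and let $\Delta\to0$.

Any weak limit of translates of $G^\Delta$ solves \eqref{model} and \eqref{jump}. If it is ancient, it is an orbit in the sets $\HH_K$, by Proposition \ref{rigid}. If not, the same follows from uniqueness and Lemma \ref{cycle}(a). By Lemma \ref{compact}, or by Gronwall's inequality in the second case, the convergence is locally uniform in the boxes. Hence for small $\Delta$ we have $G^\Delta\le C_0+1$, and $G^\Delta$ is within $\eta_l'/2$ of an orbit.

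Since the offsets are arbitrary, Lemma \ref{limit}(a) and (c) give \eqref{Hn} with half the constants for large $n$. So \eqref{Hn} holds on all of $I_n$, and the claim follows.

The numbers $\eta_l$ do not depend on the meshes. Choose $\Delta_l$ small enough for both levels $l$ and $l+1$. Choose $n_0$ large. Pass from level $l$ to $l+1$ so late that the claim holds at level $l+1$, that level $l$ has been in use since before $n/4$, and that the requirements of Section \ref{S4} are met. The claim does not involve the later cycles, because the gas coming from them was estimated only through $\tilde F\le W$. The proposition follows by induction.
\end{proof}

By the last statement of Lemma \ref{far} and continuity, \eqref{XY} and \eqref{XYall} also hold on $I_\infty$, if $T$ is small.

\subsection{Weighted $L^\infty$ estimate}

\begin{lemma}\label{envelope}
The solution of \eqref{mod} satisfies $F\le W/2$.
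\end{lemma}

\begin{proof}
The quantity $|v-\bar v|$ is unchanged by reflections. Over $I_n$ we have $\bar v\cdot\nabla\bar v+\nabla\Phi=O(c_n^{1/5})$, which is much smaller than $\varsigma$. A characteristic can leave $\mathcal D$ only with $d\ge\frac1{10}$. Hence, for small $T$ and large $n_0$, along every characteristic
\begin{equation}\label{mono}
d(t_1)^{-k}\le2\,d(t_2)^{-k}\qquad(t_1\le t_2).
\end{equation}
Put $H=e^{(3/4-t)\E}F/A_0$ and $h=\min(H,d^{-k})$. Initially $H\le\frac1{16}d^{-k}$. Along characteristics, $H$ is damped at the rate $\E+\chi_m\nu(\tilde F)$.

Call a parent \emph{slow} if its value of $d$ is at most $\min(d(v),1)/k$. By Lemma \ref{steep}(i) and conservation of energy, collisions with a slow parent contribute at most $\frac1{16}\chi_m\nu(\tilde F)d^{-k}$ to $\dot H$, if $k$ is large. The others contribute at most $CA_0\chi_mQ_+(h_1,h_1)$, where $h_1$ is the part of $h$ which is not slow.

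By Lemma \ref{steep}(ii),
\[
Q_+(h_1,h_1)\le C_k(1+|v|)^\gamma\min(d,1)^{-k}d^{-k}.
\]
For $d\ge\frac1{10}$ the resulting source is at most $(\frac1{16}\E+C)d^{-k}$. For $d_I\le d\le\frac1{10}$ on an interval $I$, its time integral is at most $C|I|^{1/2}d^{-k}$.

For $d\le d_I$, split $h_1=h_2+h_3$, where $h_2\le d(v)^{-k/3}$ and $h_3$ is the part above this level. Then $Q_+(h_2,h_2)\le Cd^{-2k/3}$. On the support of $h_1$, either $D\gtrsim(d/k)^2$ or $d\le2k\varsigma$. In both cases \eqref{XY} and \eqref{XYall} bound the $L^r$ norm of $\sF$ there by $C_kd^{-30}$. Apply Lemma \ref{steep}(ii), then \eqref{LSr} with the exponent $3.02$, and then Chebyshev's inequality. We get
\[
\int_IQ_+(h_3,h_1)\,ds\le C_k|I|^{1/2}d^{\,k/400-40}\,d^{-k}.
\]
Take $k\ge20000$. The sum of $|I|^{1/2}$ over all the intervals is small when $T$ is small and $n_0$ is large. By \eqref{mono} and Duhamel's formula, $H\le2\cdot\frac3{16}\,d^{-k}$.
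\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{envelope}, the function $F=F_{m,\alpha}$ solves the Boltzmann equation with the collision term $\chi_mQ$. By Lemma \ref{local}, it depends continuously on $\alpha$ in $L^1$. So do its states, because they are obtained by integrating the collision term along characteristics.

Let $\mathsf m_n$ and $u_n$ be the mass and the mean of $\hat w$ of the state at cycle $n$ in the region
\[
|\xi|\le\tfrac12,\qquad J\le K^3,\qquad|\hat w|_\infty\le K/2.
\]
They are continuous functions of $(\mathsf t,\alpha)$ where $\mathsf m_n>0$. Let
\[
O_n=\{(\mathsf t,\alpha):\ \mathsf m_j>\tfrac12\text{ and }|u_j|<1\text{ for }n_0\le j\le n\}.
\]
Take the numbers $\eta_l'$ small. On $\overline{O_n}$, the element of $\HH_K$ in Proposition \ref{induction} must lie in $\U_K$, and its mean velocity is close to $u_n$. By Lemma \ref{cycle}(b),
\[
\mathsf m_n>\tfrac34,\qquad\mathsf m_{n+1}>\tfrac34,\qquad|u_{n+1}-u_n/\lambda|<\lambda^{-1}-1\qquad\text{on }\overline{O_n}.
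\]
By \eqref{data} and Lemma \ref{filter}(a), $u_{n_0}$ is close to an invertible affine function of $(\mathsf t,\alpha)$. So $O_{n_0}$ is relatively compact in $\R\times(-2,2)$, and $\deg(u_{n_0},O_{n_0},0)\ne0$.

By induction, $|u_n|=1$ and $|u_{n+1}|>1$ on $\partial O_n$. Homotopy and excision give
\[
\deg(u_{n+1},O_{n+1},0)=\deg(u_{n+1},O_n,0)=\deg(u_n,O_n,0).
\]
Hence there is a point $(\mathsf t_m,\alpha_m)\in O_m$. Along a subsequence these points converge to some $(\mathsf t,\alpha)$.

Let $F$ be the maximal solution of \eqref{BE}, \eqref{BC} for this $\alpha$. Since $\chi_m\to1$ almost everywhere, Lemma \ref{local} shows that $F_{m,\alpha_m}\to F$ in $L^1$ on compact subintervals of $[0,T_*)\cap[0,T]$. If $T_*>T$, the states converge too, and $F$ has $\mathsf m_n\ge\frac12$ for all $n$. Then
\[
\|F\|_{L^\infty([0,T]\times\Omega\times\R^3)}\ge C^{-1}K_{l(n)}^{-5}\,c_n^{-3-\gamma}\tau_n^{-1}\to\infty,
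\]
which is a contradiction. So $T_*\le T$.

Lemma \ref{envelope} passes to the limit and gives $F\le Ce^{-|v|^2/4}$ for $|v|\ge3$ and $t<T_*$. If $\|F(t)\|_{L^\infty}$ were bounded along a sequence $t\uparrow T_*$, then Lemma \ref{local} would continue $F$ beyond $T_*$. Hence this norm tends to infinity. The smallness assertions follow by taking $n_0$ large. \qed

\section{Appendix}

The following local theory is standard; compare \cite{KS} for existence and \cite{Lions} for stability.

\begin{lemma}\label{local}
Let $0\le\gamma\le1$ and $0\le\chi(x)\le1$.

(a) If $0\le F_0$ and $0\le W$ are bounded by $Ce^{-2\beta_1\E}$, and $T\le\beta_1/2$, then \eqref{mod}, \eqref{BC}, with $\chi$ in place of $\chi_m$, has a unique solution on $[0,T]$.

(b) If $0\le F_0\le Ce^{-\beta_0\E}$, then \eqref{BE}, \eqref{BC} has a solution for a time depending only on $C$ and $\beta_0$, for fixed $B$ and $\Phi$.

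(c) Let $F$ and $G$ be solutions with the collision terms $\chi Q$ and $\chi'Q$, and let $\Psi=1+\|\Phi\|_\infty+\E$. With a constant depending only on $G$ and on the time interval,
\[
\|\Psi(F-G)(t)\|_{L^1}\le C_G\Big(\|\Psi(F-G)(0)\|_{L^1}+\int_0^t\|\Psi(\chi-\chi')Q(G,G)\|_{L^1}\Big).
\]
\end{lemma}

\begin{proof}
The characteristic flow is defined almost everywhere and preserves the measure and $\E$.

(a) Solve the linear equation obtained by freezing $\tilde F$. Measure differences against the weight $e^{\Lambda t-(\beta_1-t)\E}$. The source of a difference is at most $C(1+|v|)^\gamma$ times the weight, and integration in time divides it by $\Lambda+\E$. For large $\Lambda$ the map is a contraction.

(b) Apply (a) with $W=2Ce^{-(\beta_0-t)\E}$. Since
\[
Q_+(W,W)=\nu(W)W\le(\tfrac14\E+C')W,
\]
the solution stays below $W$ for a short time.

(c) Let $H=\min(F,G)$. Where $G>F$,
\[
Q(G,G)-Q(F,F)\le Q_+(G,G)-Q_+(H,H)-(G-H)\nu(G)+H\nu\big((F-G)_+\big),
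\]
and the right side is nonnegative elsewhere. Since $\Psi$ is a collision invariant, the integral of the right side against $\Psi$ equals $\int\Psi H\nu(|F-G|)$. This is at most $C_G\int\Psi|F-G|$. Finally, $\int\Psi(F-G)$ is conserved, and Gronwall's inequality gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} V.I. Arnold, \emph{Mathematical Methods of Classical Mechanics}, 2nd ed., Springer, 1989, Chapter 10.

\bibitem{BCGJVY} J. Bedrossian, J. Chen, M.P. Gualdani, S. Ji, V. Vicol, J. Yang, \emph{Finite time singularities in the Landau equation with very hard potentials}, arXiv:2602.05981.

\bibitem{Car} T. Carleman, \emph{Sur la th\'eorie de l'\'equation int\'egrodiff\'erentielle de Boltzmann}, Acta Math. 60 (1933), 91--146.

\bibitem{DV} L. Desvillettes, C. Villani, \emph{On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. 159 (2005), 245--316.

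\bibitem{DL} R.J. DiPerna, P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.

\bibitem{DLM} R.J. DiPerna, P.-L. Lions, Y. Meyer, \emph{$L^p$ regularity of velocity averages}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991), 271--287.

\bibitem{DHWY} R.J. Duan, F.M. Huang, Y. Wang, T. Yang, \emph{Global well-posedness of the Boltzmann equation with large amplitude initial data}, Arch. Ration. Mech. Anal. 225 (2017), 375--424.

\bibitem{DKL} R.J. Duan, G. Ko, D. Lee, \emph{The Boltzmann equation with large-amplitude initial data and specular reflection boundary condition}, arXiv:2011.01503.

\bibitem{DW} R.J. Duan, Y. Wang, \emph{The Boltzmann equation with large-amplitude initial data in bounded domains}, arXiv:1703.07978.

\bibitem{NC} \emph{Finite-time singularities in the non-cutoff Boltzmann equation with very hard potentials}, arXiv:2612.22151.

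\bibitem{GHS} W. Golding, C. Henderson, L. Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.

\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.

\bibitem{GMM} M.P. Gualdani, S. Mischler, C. Mouhot, \emph{Factorization of non-symmetric operators and exponential $H$-theorem}, M\'em. Soc. Math. Fr. 153 (2017).

\bibitem{Guo} Y. Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. 197 (2010), 713--809.

\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, \emph{A kinetic concentration criterion for large-data Boltzmann dynamics}, arXiv:2610.12093.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, \emph{On blow-up for the cut-off Boltzmann equation with very hard potentials}, arXiv:2611.02970.

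\bibitem{KS} S. Kaniel, M. Shinbrot, \emph{The Boltzmann equation. I. Uniqueness and local existence}, Comm. Math. Phys. 58 (1978), 65--84.

\bibitem{Kim} C. Kim, \emph{Boltzmann equation with a large potential in a periodic box}, Comm. Partial Differential Equations 39 (2014), 1393--1423.

\bibitem{KL} J.-I. Kim, D. Lee, \emph{On the large amplitude solution of the Boltzmann equation with large external potential and boundary effects}, arXiv:2409.16814.

\bibitem{LG} T. Lahaye, D. Gu\'ery-Odelin, \emph{Discrete-step evaporation of an atomic beam}, Eur. Phys. J. D 33 (2005).

\bibitem{Lions} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications. I, II}, J. Math. Kyoto Univ. 34 (1994), 391--427, 429--461.

\bibitem{LRW} O.J. Luiten, M.W. Reynolds, J.T.M. Walraven, \emph{Kinetic theory of the evaporative cooling of a trapped gas}, Phys. Rev. A 53 (1996), 381--389.

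\bibitem{Man} E. Mandonnet, A. Minguzzi, R. Dum, I. Carusotto, Y. Castin, J. Dalibard, \emph{Evaporative cooling of an atomic beam}, Eur. Phys. J. D 10 (2000), 9--18.

\bibitem{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics III: Scattering Theory}, Academic Press, 1979.

\bibitem{Uk} S. Ukai, \emph{On the existence of global solutions of mixed problem for non-linear Boltzmann equation}, Proc. Japan Acad. 50 (1974), 179--184.

\bibitem{WW} G. Wang, Y. Wang, \emph{Global stability of Boltzmann equation with large external potential for a class of large oscillation data}, arXiv:1811.06153.

\end{thebibliography}
\end{document}
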